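\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\FT}{\mathfrak F}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Est}{E_{\mathrm{st}}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
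\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}

\title{Stringy mirror symmetry for special nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fu, Ruan and Wen have conjectured that certain finite covers of Springer dual
special nilpotent orbit closures in $\mathfrak{sp}_{2n}$ and
$\mathfrak{so}_{2n+1}$ have the same stringy $E$-function. They proved this
for the parabolic covers of Richardson orbits.

We prove the conjecture in a stronger form: for every special orbit, the cover
attached to any subgroup of Lusztig's canonical quotient has a mirror. The
common stringy $E$-function is computed from the Weyl group alone, by a
degenerate form of the Lusztig--Shoji algorithm.
\end{abstract}

\maketitle

\section{Introduction}

The groups $\Sp_{2n}$ and $\SO_{2n+1}$ have the same Weyl group $W$, and the
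special nilpotent orbits of each are indexed by the families of characters of
$W$. Two orbits $\cO_C$ and $\cO_B$ attached to the same family are called
\emph{Springer dual}. They have the same dimension, and Lusztig~\cite{L4}
proved that their special pieces have the same number of points over a finite
field.

Fu, Ruan and Wen~\cite{FRW} proposed to view Springer duality as a mirror
symmetry. They call two varieties a \emph{mirror pair} if their stringy
$E$-functions, in the sense of Batyrev~\cite{Ba}, are equal. The normalized
closures of $\cO_C$ and $\cO_B$ need not be a mirror pair, so one must pass to
finite covers. Their Conjecture~1.10 says that if $\cO_C$ is rigid, then its
universal cover is a mirror of $\cO_B$, and that the covers induced from such a
pair are again mirrors. They prove the case of covers induced from the zero
orbit. There both sides have crepant resolutions by cotangent bundles of flag
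varieties, whereas in general there is no crepant resolution and the stringy
$E$-function need not be a polynomial. Related work on Hitchin systems and on
Spaltenstein varieties appears in~\cite{WWW,WW}. To our knowledge the
conjecture has remained open.

Our starting point is the paper of Achar and Aubert~\cite{AA}. They run the
Lusztig--Shoji algorithm for a reflection group with no variety at hand, let
triangularity, orthogonality and positivity single out a solution, and then
read that solution as geometry. An invariant that can be obtained in this way
cannot distinguish $\Sp_{2n}$ from $\SO_{2n+1}$. Geck and Malle~\cite{GM} had
earlier proposed such an algorithm, with families as blocks, for the point
counts of special pieces.

In this paper we show that stringy $E$-functions are invariants of this kind.
The usual matrix of fake degrees has to be replaced by a degenerate one. The
result is stronger than the conjecture. The canonical quotients $A_C$ and $A_B$
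of any two Springer dual special orbits are in duality, and \emph{for every
subgroup $H\subset A_C$, the covers attached to $H$ and to $H^\perp$ are a
mirror pair}. In particular, the asymmetry between the two types reported in
\cite[Proposition~1.9]{FRW} does not occur; see Section~\ref{ss:min}.

As in~\cite{GWZ}, the proof interprets stringy $E$-functions as $p$-adic
volumes. Here the volumes are nilpotent orbital integrals, and we study them
with the methods of Barbasch--Moy~\cite{BM}, DeBacker~\cite{D1,D2},
Schneider--Stuhler~\cite{SS} and Waldspurger~\cite{W1,W2,W3}. The link between
stable nilpotent orbital integrals and families in classical groups was
established in~\cite{W2}, following conjectures of Assem. The calculation in
Section~\ref{ss:lead} is of the same kind as calculations made there.

Section~\ref{sect:LS} describes the algorithm. In Section~\ref{sect:BC} we
state the main theorem and deduce the conjecture from it.
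Section~\ref{sect:comp} compares the theorem with direct calculations, and
Section~\ref{sect:proof} contains its proof.

\section{A degenerate Lusztig--Shoji algorithm}\label{sect:LS}

Let $W$ be a finite Coxeter group with $N$ reflections, acting on the span $V$
of its roots. Let $a$ be Lusztig's $a$-function on $\Irr(W)$, so that $a(1)=0$
and $a(\sgn)=N$. Write $R(\varphi)$ for the fake degree of a class function,
and $[j]=(q^j-1)/(q-1)$. Put
\[
(\varphi,\varphi')_{W,t}=\frac1{|W|}\sum_{w\in W}\varphi(w)\varphi'(w)
\frac{\det_V(1-tw)}{\det_V(q-w)},
\]
and let $\Omega(t)$ be the matrix of this form in the basis $\Irr(W)$. It is
positive definite for $q>1>|t|$. Hence the equation
\[
P\Lambda P^{\mathrm{tr}}=\Omega(t)
\]
has a unique solution over $\Q(q,t)$ such that
$P_{\chi,\chi'}=\delta_{\chi,\chi'}$ when $a(\chi')\le a(\chi)$, and
$\Lambda_{\chi,\chi'}=0$ when $a(\chi')\ne a(\chi)$. Forms of this kind define
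Shoji's Macdonald functions~\cite{Sh}.

We need the value $t=1$, and we write $(\ ,\ )_W=(\ ,\ )_{W,1}$. This form
also underlies the elliptic fake degrees of~\cite{CO}. It only sees the
\emph{elliptic} elements, those with no nonzero fixed vector in $V$. To make
up for its degeneracy we use all parabolic subgroups at once.

\begin{defn}\label{defn:limit}
A \emph{limit character} of $\chi\in\Irr(W)$ is a $\Q(q)$-valued class
function $\tilde\chi$ such that:
\begin{enumerate}
\item $\tilde\chi-\chi$ is a linear combination of characters $\chi'$ with
$a(\chi')>a(\chi)$;
\item $(\tilde\chi|_{W'},\chi')_{W'}=0$ for every parabolic subgroup
$W'\subseteq W$ and every $\chi'\in\Irr(W')$ with $a(\chi')>a(\chi)$.
\end{enumerate}
(For non-crystallographic $W$, extend scalars from $\Q$ to $\mathbb R$.)
If $\tilde\chi$ exists and is unique, we put
\[
\cE(\chi)=q^{N-a(\chi)}R(\tilde\chi\otimes\sgn).
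\]
\end{defn}

\begin{prop}
If $\chi$ has a unique limit character, then the row of $P^{-1}$ indexed by
$\chi$ is regular at $t=1$, and its value there is $\tilde\chi$.
\end{prop}

\begin{proof}
Let $U$ be the span of the $\chi'$ with $a(\chi')>a(\chi)$, and let $L_t$ be
its orthogonal complement for $\Omega(t)$. The row in question is the
projection of $\chi$ to $L_t$ along $U$. Let $L_1$ be the limit of $L_t$ in
the Grassmannian. For $\chi'$ as in~(2) we have $\Ind_{W'}^W\chi'\in U$, by
\cite[\S4.1]{L1}. Moreover
\[
(\varphi,\Ind\chi')_{W,t}
=\Bigl(\frac{1-t}{q-1}\Bigr)^{\operatorname{rk}W-\operatorname{rk}W'}
(\varphi|_{W'},\chi')_{W',t}.
\]
So all elements of $L_1$ satisfy~(2). Uniqueness gives $L_1\cap U=0$, and the
assertion follows.
\end{proof}

\begin{example}\label{ex:dih}
Let $W$ be dihedral of order $2m$, and let $a(\chi)=1$. The only condition is
$(\tilde\chi,\sgn)_W=0$. For $0\le j\le m$, the sum
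$\sum_{\zeta^m=1}\zeta^j/((q-\zeta)(q-\zeta^{-1}))$ is proportional to
$q^j+q^{m-j}$. Taking second differences in $j$, we find
\[
\tilde\chi=\chi+\frac{R(\chi)}{q[m-1]}\sgn,\qquad
\cE(\chi)=q^{m-2}\frac{[m]}{[m-1]}R(\chi).
\]
\end{example}

\section{The groups of types $B$ and $C$}\label{sect:BC}

Let $W=W(B_n)$. Its characters are indexed by bipartitions $(\alpha,\beta)$ of
$n$, and $((n),\varnothing)$ is the trivial character. The \emph{symbol} of
$(\alpha,\beta)$ has top row $(\alpha_j-j+1)_{j\ge1}$ and bottom row
$(\beta_j-j)_{j\ge1}$. Let $z_1\ge z_2\ge\cdots$ be the list of all its
entries. A family $\cF$ consists of the characters with a given list $z$.

Fix $\cF$. The entries occurring just once are the \emph{singles}. They occupy
positions $i_0<\dots<i_{2k}$, with $i_l\equiv l+1\pmod 2$. A character in
$\cF$ amounts to a choice of $k+1$ singles for the top row. Put
\[
I_0=[1,i_0],\qquad I_l=[i_{l-1},i_l]\quad(1\le l\le 2k),\qquad
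I_{2k+1}=[i_{2k},\infty).
\]
Consider the sequences
\[
\tilde\lambda^C_i=2z_i+2\lfloor i/2\rfloor,\qquad
\tilde\lambda^B_i=2z_i+2\lceil i/2\rceil-1.
\]
They increase only where $z_i=z_{i+1}$, with $i$ odd in type $C$ and even in
type $B$. Replace each such ascent $(m-1,m+1)$ by $(m,m)$. The results are the
Jordan types $\lambda^C$ and $\lambda^B$ of the special orbits $\cO_C$ and
$\cO_B$ attached to $\cF$. Both orbits have dimension $2N-2a(\chi)$, for
$\chi\in\cF$.

Call $I_l$ \emph{good} if $l$ is odd in type $C$, or even in type $B$. The
good intervals index the even parts of $\lambda^C$, respectively the odd parts
of $\lambda^B$. Equal parts of this parity lie in the same good interval.

Let $A_C$ and $A_B$ be the $\mathbb F_2$-vector spaces with coordinates
indexed by the odd, respectively even, $l\in[1,2k]$. They are dual under
\[
\langle x,y\rangle=\sum_{l<l'}x_ly_{l'}\qquad(x\in A_C,\ y\in A_B).
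\]
The centralizer of an element of $\cO_C$ or $\cO_B$ acts orthogonally on the
multiplicity space of each nonzero part indexed by a good interval. Multiplying
the determinants over the distinct parts in each $I_l$ gives a surjection from
the centralizer onto $A_C$ or $A_B$. This is Lusztig's canonical quotient
\cite[\S13.1]{L1}, as one also sees from Proposition~\ref{prop:lead} with
$\rho^1=\varnothing$.

A subgroup $H\subset A_C$ thus defines a Galois cover of $\cO_C$ with group
$A_C/H$. Let $X^C_H$ be the normalization of $\overline{\cO}_C$ in this cover,
and define $X^B_H$ for $H\subset A_B$ likewise. These varieties have canonical
Gorenstein singularities~\cite{Br}. The top power of the Kirillov--Kostant form
trivializes their canonical sheaves. For a log resolution with exceptional
divisors $D_i$ of discrepancy $a_i$, and with $q=uv$, the stringy $E$-function
is
\begin{equation}\label{eqn:Est}
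\Est=\sum_I E(D_I^\circ;u,v)\prod_{i\in I}\frac1{[a_i+1]}.
\end{equation}

Finally, let $\chi\in\cF$ and $1\le l\le 2k$. Put $y_l(\chi)=1$ if the singles
in positions $i_{l-1}$ and $i_l$ lie in the same row, and $y_l(\chi)=0$
otherwise. The odd and even coordinates give vectors $y^C(\chi)\in A_C$ and
$y^B(\chi)\in A_B$, which together determine $\chi$.

\begin{thm}\label{thm:main}
Every irreducible character of $W(B_n)$ has a unique limit character. For
every family $\cF$ and every subgroup $H\subset A_C$,
\[
\Est(X^C_H)=\Est(X^B_{H^\perp})=
\sum_{\substack{\chi\in\cF\\ y^C(\chi)\in H,\ y^B(\chi)\in H^\perp}}\cE(\chi).
\]
\end{thm}

\begin{cor}
Conjecture~1.10 of~\cite{FRW} holds:
\begin{enumerate}
\item If $\cO_C$ is rigid and special, then the normalization of
$\overline{\cO}_C$ in the universal cover of $\cO_C$ and the normalization of
$\overline{\cO}_B$ form a mirror pair.
\item The covers induced from such a pair, along dual parabolic subgroups,
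form a mirror pair.
\end{enumerate}
\end{cor}

\begin{proof}
For a rigid special orbit, $\pi_1(\cO_C)$ equals the canonical quotient
\cite[Theorem~1.6]{FRW}. So (1) is the case $H=0$.

The cover induced from $X$ along a parabolic subgroup $P$ with nilradical
$\fu$ is the Stein factorization of $G\times^P(X\times\fu)\to\g$. The
birational map from $G\times^P(X\times\fu)$ to this cover is crepant, because
the smooth locus of the source is symplectic. The stringy $E$-function of the
cover is therefore $E(G/P)\,q^{\dim\fu}\Est(X)$. The first two factors are the
same for dual parabolic subgroups, so (2) follows from (1).
\end{proof}

\section{Comparison with direct calculations}\label{sect:comp}

\subsection{Rank two}
The middle family of $W(B_2)$ consists of the reflection character and two
linear characters. By Example~\ref{ex:dih}, the value of $\cE$ is
$q^3(1+q^2)[4]/[3]$ on the first and $q^4[4]/[3]$ on the others. For either
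choice of $H$, the sum in Theorem~\ref{thm:main} contains the reflection
character and one linear character, so it equals $q^3[4]$. This is the
$E$-polynomial of the crepant resolutions, which are the cotangent bundles of
$\mathbb P^3$ and of the three-dimensional quadric.

\subsection{The smallest nonzero special orbit}\label{ss:min}
The case $H=A_C$ of the theorem gives positive answers to Questions~1.5
and~1.8 of~\cite{FRW}. This contradicts Proposition~1.9 in the arXiv version of
that paper. We therefore check its first example by hand, independently of our
proof.

Let $\lambda^C=(2^2,1^{2n-4})$ and $\lambda^B=(3,1^{2n-2})$. The double cover
$X_0^B$ is the minimal orbit closure in $\mathfrak{so}_{2n+2}$. Both varieties
have dimension $4n-2$, so their volume forms have weight $2n-1$ under dilation.
Blowing up the vertex of $X_0^B$ gives a line bundle over the orthogonal
Grassmannian $\mathrm{OG}(2,2n+2)$. Its zero section has discrepancy $2n-2$, so
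\[
\Est(X_0^B)=\frac{[2n][2n-2][n+1]}{[2][n-1]}\cdot\frac{q^{2n-1}}{[2n-1]}.
\]

The variety $\overline{\cO}_C$ is resolved by the symmetric square of the
tautological bundle on the isotropic Grassmannian $\mathrm{IG}(2,2n)$. If the
volume form vanishes to order $b$ along $\det=0$, its weight is $3+2b$. Hence
$b=n-2$. Blowing up the zero section gives a log resolution, and
\[
\Est(\overline{\cO}_C)=\frac{[2n][2n-2]}{[2]}
\Bigl(q^2+\frac{1+q}{[n-1]}\Bigr)\frac{q^{2n-1}}{[2n-1]}.
\]
The factor in parentheses is $[n+1]/[n-1]$, so the two functions agree.

\section{Proof of Theorem~\ref{thm:main}}\label{sect:proof}

\subsection{Outline}
We encode nilpotent distributions on a $p$-adic Lie algebra by functions on
its finite reductive quotients. Support conditions then detect the span of the
orbital integrals of dimension at most $d$ (Lemma~\ref{lem:sys}).
Orthogonality relations detect the span of those of dimension at least $d$
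(Proposition~\ref{prop:orth}). For distributions that come from class
functions on $W$, these become the two conditions of
Definition~\ref{defn:limit}. Finally we match the leading terms of these
distributions with the covers $X_H$.

\subsection{Nilpotent distributions}
Let $F$ be a finite unramified extension of $\Q_p$, with $p$ large in terms of
$n$. Let $\fo$ be its ring of integers, $\varpi$ a uniformizer, and $\Fq$ its
residue field. Let $G$ be a product of general linear groups and at most one
split group $\Sp_{2m}$ or $\SO_{2m+1}$, of rank at most $n$. In this section
$W$ is the Weyl group of $G$, and groups are identified with their $F$-points.
Fix the trace form $\langle\ ,\ \rangle$ on $\g$, and a character $\psi$ of
$F$ that is trivial on $\varpi\fo$ but not on $\fo$.

Each nilpotent $G$-orbit $\cO$ carries the Kirillov--Kostant measure
$\mu_\cO$, formed with the self-dual measure on $F$, for which
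$\vol(\fo)=q^{1/2}$. Let $J=J^G$ be the span of the $\mu_\cO$, graded by
$d=\dim\cO$. For $\mu\in J_d$, the Fourier transform $\hat\mu$ is a locally
integrable function, and $\hat\mu(\varpi^2X)=q^d\hat\mu(X)$. We refer
to~\cite{HC} for this, for Shalika germs, and for the density of regular
orbital integrals among invariant distributions.

Let $\cB$ be the reduced building. We write $\g_{x,r}$ and $G_{x,r}$ for the
Moy--Prasad filtrations~\cite{MP}. For a facet $\sigma\ni x$, put
$\g_\sigma=\g_{x,0}$, $\g_\sigma^+=\g_{x,0+}$ and
$\bar\g_\sigma=\g_\sigma/\g_\sigma^+$, and similarly for groups.

A \emph{system} is a $G$-equivariant family of functions $u_\sigma$ on the
$\bar\g_\sigma$, supported on nilpotent elements, with the following property.
If $\sigma\subset\bar\tau$, then $u_\tau(X)$ is the sum of $u_\sigma$ over the
cosets contained in $X$. Each $\mu\in J$ gives a system, in which
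$\mu_\sigma(X)$ is the measure of the coset $X$.

We use the following results of~\cite{BM,D2}. An $\mathfrak{sl}_2$-triple
through a nilpotent $e\in\bar\g_\sigma$ lifts to $\g_\sigma$. The orbit
$\cO(\sigma,e)$ of the lift of $e$ is the unique nilpotent orbit of least
dimension meeting the coset $e$, and it meets this coset in one
$G_\sigma^+$-orbit. Every nilpotent orbit arises in this way. If
$\sigma\subset\bar\tau$, then $\bar\g_\tau$ is identified with a Levi
subalgebra of $\bar\g_\sigma$, and $\cO(\tau,e)=\cO(\sigma,e)$. Any two pairs
giving the same orbit are linked by such moves and by conjugation. The last
fact is \cite[Theorem~5.6.1]{D2}, since two facets with the same affine span
are joined by a gallery in that span.

Let $\cC_{\le d}$ be the space of systems with $u_\sigma(e)=0$ whenever
$\dim\cO(\sigma,e)>d$. Write $d(e)$ for the dimension of the orbit of $e$
under the reductive quotient at $\sigma$.

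\begin{lem}\label{lem:sys}
If $\cO=\cO(\sigma,e)$, then $(\mu_\cO)_\sigma(e)=q^{-d(e)/2}$. For every $d$,
the map $J_{\le d}\to\cC_{\le d}$ is bijective.
\end{lem}

\begin{proof}
Let $E$ be the lift of $e$, with centralizer $\mathfrak z\subset\g$. By the
exponential map, the volume of $G_\sigma^+\cdot E$ is that of the image of
$\g_\sigma^+$ in $\g/\mathfrak z$. Since $p$ is large, $\g_\sigma$ and
$\g_\sigma^+$ are direct sums of standard irreducible
$\mathfrak{sl}_2(\fo)$-lattices. Hence the dual of this image under
$\psi\langle E,[\ ,\ ]\rangle$ is the image of $\g_\sigma$, and the index is
$|[e,\bar\g_\sigma]|=q^{d(e)}$. This gives the formula. Injectivity follows by
triangularity.

Let $u\in\cC_{\le d}$, and consider a move between $(\tau,e)$ and $(\sigma,e)$
with $\dim\cO(\tau,e)=d$. Only the cosets meeting $\cO(\tau,e)$ contribute to
$u_\tau(e)$, and they form one $G_\tau^+$-orbit. So $u_\tau(e)$ is a positive
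multiple of $u_\sigma(e)$. Subtract an element of $J_d$ to make $u$ vanish at
one pair for each orbit of dimension $d$. Then $u$ vanishes at all such pairs,
and we conclude by induction on $d$.
\end{proof}

From now on we identify $J$ with the space of systems.

\subsection{Green functions}
Let $W_\sigma\subset W$ be the Weyl group of $\bar G_\sigma$, and let
$N_\sigma$ be its number of reflections. For $w\in W_\sigma$, let $T_w$ be a
maximal torus of type $w$. Let $Q_w$ be its Green function, regarded as a
function on nilpotent elements, and put
$Q^\varphi_\sigma=|W_\sigma|^{-1}\sum_w\varphi(w)Q_w$. For a function $u$ on
$\bar\g_\sigma$, put $\hat u(X)=\sum_Yu(Y)\psi\langle X,Y\rangle$. Let $\FT u$
be the restriction of $\hat u$ to the nilpotent set, extended by zero. We need
the following facts; see \cite[\S24]{L3} and~\cite{Kaz,Le}.
\begin{itemize}
\item[(G1)] $|\bar G_\sigma|^{-1}\sum_XQ^\varphi_\sigma(X)Q^{\varphi'}_\sigma(X)
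=|W_\sigma|^{-1}\sum_w\varphi(w)\varphi'(w)|T_w|^{-1}$. Also $Q_\sigma^1=1$ on
the nilpotent set, and $Q_\sigma^\varphi(0)=R(\varphi)$.
\item[(G2)] Harish-Chandra induction and restriction of $Q^\varphi_\sigma$
correspond to induction and restriction of $\varphi$.
\item[(G3)] If $u$ is either $Q_w$ or the characteristic function of the orbit
of a regular element of $\Lie T_w$, then $\FT u=\sgn(w)q^{N_\sigma}Q_w$.
\item[(G4)] The $Q_w$ have the same span as the characteristic functions,
extended by zero, of the local systems occurring in the Springer
correspondence. The characteristic functions of the other irreducible
equivariant local systems are orthogonal to this span.
\end{itemize}

Let $\pi$ be the orthogonal projection onto the span of the $Q_w$. It commutes
with the symmetric operator $\FT$, by (G3). By (G2) it acts on systems, and by
(G4) it preserves each $J_{\le d}$. By (G1) and (G3), if
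$\pi u_\sigma=q^{-N_\sigma}Q_\sigma^\varphi$, then
\begin{equation}\label{eqn:coord}
\hat u_\sigma(\gamma)=\sgn(w)\varphi(w)\qquad
\text{for regular }\gamma\in\Lie T_w.
\end{equation}

A class function $\varphi$ on $W$ defines a system
$u^\varphi=(q^{-N_\sigma}Q^{\varphi}_\sigma)_\sigma$, by (G2). Let $S=S^G$ be
the space of these systems. By (G1) and (G3),
\begin{equation}\label{eqn:unit}
\mu(\g(\fo))=(\pi\mu)(\g(\fo)),\qquad
u^\varphi(\g(\fo))=R(\varphi\otimes\sgn).
\end{equation}

\subsection{Orthogonality relations}
Let $MU$ be a parabolic subgroup of $G$, and let $A_M$ be the split centre of
$M$. The union of the apartments of $M$ in $\cB$ is a product
$\cB(M)\times\fa$, with $\fa$ a Euclidean space. Choose
$\zeta\in(\Lie A_M)(\fo)$ on which every root outside $M$ takes a unit value.

Fix $\mu\in J$ and a facet $\tau$ of $\cB(M)$. If $\sigma$ is a facet of $\cB$
that is open in $\tau\times\fa$, then $\bar\g_\sigma=\bar\m_\tau$. Let
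$\sigma'$ be a face of $\sigma$ in $\tau\times\fa$, and let $Y\in\bar\m_\tau$
be nilpotent. The value $\hat\mu_\sigma(Y)=\hat\mu_\sigma(\bar\zeta+Y)$ is the
average of $\hat\mu_{\sigma'}$ over the translate by $\bar\zeta+Y$ of a
nilradical. This translate lies in one conjugacy class, so
\begin{equation}\label{eqn:desc}
\hat\mu_\sigma(Y)=\hat\mu_{\sigma'}(\bar\zeta+Y).
\end{equation}
It follows that $v_\tau=\FT\mu_\sigma$ does not depend on $\sigma$. Regard
$v_\tau$ as a function on $\m$ supported on $\m_\tau$. For $\nu\in J^M$, put
\[
f_\mu=\sum_{\tau}\frac{(-1)^{\dim\tau}}{\vol(M_\tau)}\,v_\tau,\qquad
\Omega_M(\mu,\nu)=\nu(f_\mu).
\]
Here $\tau$ runs over the facets of a closed alcove of $\cB(M)$, and the Haar
measure is normalized by $\vol(M_\tau)=q^{-N_\tau}|\bar M_\tau|$. Note that
$\Omega_G$ is symmetric, and that
$\Omega_M(\pi\mu,\nu)=\Omega_M(\mu,\pi\nu)$.

The next lemma is modelled on the character formula of~\cite{SS}.

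\begin{lem}\label{lem:EP}
Let $Y\in\m$ be regular semisimple and topologically nilpotent. If $Y$ is
elliptic in $\m$, then the orbital integral of $f_\mu$ at $Y$, taken over
$A_M\backslash M$, is $c_M\hat\mu(\zeta+Y)$ for a constant $c_M>0$. If $Y$ is
not elliptic, the orbital integral is zero.
\end{lem}

\begin{proof}
Let $M^0$ be the subgroup generated by the parahoric subgroups of $M$. The
family $(v_\tau)$ is $M$-equivariant and $A_MM^0$ has finite index in $M$, so
we may integrate over $M^0$.

\emph{The elliptic case.} The set
$\Sigma=\{x\in\cB(M):Y\in\m_x\}\times\{0\}\subset\cB$ is nonempty, compact and
convex. The integral is $\sum_{\tau\subset\Sigma}(-1)^{\dim\tau}v_\tau(Y)$.
Put $X=\zeta+Y$. For $Z\in\g$, let $r(Z)$ be the least $r\ge0$ such that
$Z\in\g_{x,-r}$ for some $x\in\Sigma$. The function $r(Z)$ takes a discrete set
of values, and its level sets are compact and open.

Fix $r\ge0$. Subdivide $\Sigma$ into polyhedral cells on which the lattices
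$\g_{x,-r}$ are constant. If $r(Z)=r$, then
$\{x\in\Sigma:Z\in\g_{x,-r}\}$ is a nonempty convex subcomplex, so its Euler
characteristic is $1$. Therefore
\begin{equation}\label{eqn:shell}
\int_{r(Z)=r}\psi\langle X,Z\rangle\,d\mu
=\sum_{c}(-1)^{\dim c}\int_{L_c}\psi\langle X,Z\rangle\,d\mu,
\end{equation}
where $L_c=\{Z\in\g_{x,-r}:r(Z)=r\}$ for $x\in c$. For $r=0$,
equation~\eqref{eqn:desc} shows that the right side is
$\sum_\tau(-1)^{\dim\tau}v_\tau(Y)$. We claim that it vanishes for $r>0$.

By convexity, $Z\in\g_{x,-r}$ lies outside $L_c$ exactly when
$Z\in\g_{x',-r+}$ for points $x'\in\Sigma$ arbitrarily near $x$. So $L_c$ is a
union of cosets of $\g_{x,-r+}$. Averaging over $G_{x,r}$ shows that the coset
of $Z$ contributes zero unless $[X,Z]\in\g_{x,-r+}$. It remains to show that a
nilpotent $Z$ with this property does not lie in $L_c$.

The image $\bar Z$ of $Z$ in $\g_{x,-r}/\g_{x,-r+}$ commutes with
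$\bar\zeta+\bar Y$. Hence it comes from $\m$ and commutes with $\bar Y$. Since
$Z$ is nilpotent, $\bar Z$ is unstable under $\bar G_x$~\cite{MP}. We may
assume $\bar Z\neq0$. Kempf's optimal parabolic subgroup~\cite{Ke} is defined
over $\Fq$ and contains the stabilizer of $\bar Z$. In particular it contains
$\exp\bar Y$ and the reduction of $A_M$. So there is an optimal cocharacter in
a split maximal torus of $\bar M_x$. It has positive weights on $\bar Z$ and
nonnegative weights on $\bar Y$. Removing its component in $\fa$ does not
change these weights. A small displacement of $x$ in the resulting direction
gives $x'\in\Sigma$ with $Z\in\g_{x',-r+}$. This proves the claim.

The argument uses only the images of $X$ in the $\bar\g_x$ for $x\in\Sigma$.
It therefore applies on a neighbourhood of $X$. Summing~\eqref{eqn:shell} over
$r$ gives $\hat\mu(X)=\sum_\tau(-1)^{\dim\tau}v_\tau(Y)$.

\emph{The non-elliptic case.} Now $Y$ is elliptic in the Levi factor $L$ of a
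proper parabolic subgroup $LU'$ of $M$. Let $T$ be the centralizer of $Y$ in
$M^0$. The integral is
\[
\sum_{\tau\bmod T}(-1)^{\dim\tau}\vol(T\cap M_\tau)^{-1}v_\tau(Y).
\]
Each $U'$-orbit of facets contains one facet $\tau'$ of
$\cB(L)\times\fa'\subset\cB(M)$. The sum of $v_\tau(Y)$ over this orbit is
$|\det(\ad Y|\fu')|^{-1}$ times the average of $v_{\tau'}$ over
$Y+(\fu'\cap\m_{\tau'})$. By~\eqref{eqn:desc} for $L$, this depends only on
the facet $\tau_L$ of $\cB(L)$ below $\tau'$. Choose a lattice
$\Gamma\subset A_L\cap M^0$ acting cocompactly on $\fa'$. The total coefficient
of $\tau_L$ is proportional to the Euler characteristic of
$\tau_L\times(\fa'/\Gamma)$. This is zero because $\fa'\ne0$.
\end{proof}

\begin{prop}\label{prop:orth}
An element $\mu\in J$ lies in $J_{\ge D}$ if and only if $\Omega_M(\mu,\nu)=0$
for every parabolic subgroup $MU$ and every $\nu\in J^M_d$ with
$d+2\dim U<D$.
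\end{prop}

\begin{proof}
\emph{Necessity.} We may assume $\mu\in J_D$. Let $w_M$ be Arthur's weight
factor. By \cite[\S\S5--6]{W3} and homogeneity, there is a strongly cuspidal
$f\in C_c^\infty(\g)$ whose quasi-character equals $\hat\mu$ on all compact
elements. Thus, for compact regular $X\in\m$, the weighted orbital integral
$\int f(g^{-1}Xg)w_M(g)\,dg$ is a fixed nonzero multiple of $\hat\mu(X)$ if $X$
is elliptic in $\m$, and is zero otherwise.

For $j\ge0$ and topologically nilpotent $Y\in\m$, put
\[
f_j(Y)=\int_U\int_{G(\fo)}
f\bigl(\varpi^{2j}g^{-1}u^{-1}(\zeta+Y)ug\bigr)\,w_M(u)\,dg\,du.
\]
Put $f_j(Y)=0$ for other $Y$. By Lemma~\ref{lem:EP}, the function
$f_j\in C_c^\infty(\m)$ has the same regular orbital integrals as
$cq^{jD}f_\mu$, with $c\ne0$ independent of $j$. By density,
\[
\nu(f_j)=cq^{jD}\Omega_M(\mu,\nu).
\]
The map $u\mapsto u^{-1}(\zeta+Y)u-(\zeta+Y)$ from $U$ to $\fu$ is bijective,
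and its Jacobian is a unit. Its inverse is polynomial in its argument, in $Y$,
and in the inverse of the Jacobian. Moreover $w_M(u)$ is bounded by a
polynomial in $\log\|u\|$. Hence $f_j$ is supported in $\varpi^{-2j}$ times a
fixed lattice, and $|f_j|\le C(1+j)^nq^{2j\dim U}$. So
\[
|\nu(f_j)|\le C'(1+j)^nq^{j(d+2\dim U)}.
\]
Letting $j\to\infty$ gives $\Omega_M(\mu,\nu)=0$.

\emph{Sufficiency.} Consider the lowest nonzero component of $\mu$. By
necessity, it is enough to prove the following: if $0\ne\mu\in J_D$, then
$\Omega_M(\mu,\nu)\ne0$ for some $M$ and some $\nu$ of degree $D-2\dim U$.

Parabolic induction $J^M\to J^G$ raises degrees by $2\dim U$. Let
$I^M\subset J^M$ be the sum of the images of induction from proper Levi
subgroups. We first show that $\nu\in I^M$ whenever $\hat\nu$ vanishes on the
elliptic set. Suppose that $I^M$ kills a test function. Then the non-elliptic
orbital integrals of that function vanish near $0$. After we cut it off by a
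small invariant open and closed neighbourhood of the nilpotent cone, they vanish
everywhere. The same then holds for its Fourier transform, because constant
terms commute with the Fourier transform. By Weyl's integration formula, $\nu$
kills the function. Thus $\nu\in I^M$.

Choose graded complements to the $I^M$ that are stable under the normalizers
$N_G(M)$. We can write $\mu=\sum_M\Ind\nu_M$, summed over conjugacy classes of
Levi subgroups, where $\nu_M$ lies in the chosen complement, is
$N_G(M)$-invariant, and has degree $D-2\dim U$. Take $M$ of largest dimension
with $\nu_M\ne0$. The formula for the Fourier transform of an induced
distribution gives
\[
\hat\mu(\zeta+Y)=|N_G(M)/M|\,\hat\nu_M(Y)
\]
for topologically nilpotent elliptic $Y\in\m$. By Lemma~\ref{lem:EP}, the germ
at $0$ of the orbital integrals of $f_\mu$ is nonzero and homogeneous of degree
$D-2\dim U$. The Shalika germ expansion now supplies $\nu$.
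\end{proof}

\subsection{Class functions on $W$}

\begin{prop}\label{prop:S}
The projection $\pi$ preserves the grading of $J$, and $S$ is a graded
subspace. For real $\varphi$, we have $u^\varphi\in J_{\ge D}$ if and only if
$(\varphi|_{W_M},\varphi')_{W_M}=0$ for all $MU$ and all $\varphi'$ with
$u^{\varphi'}\in J^M_{<D-2\dim U}$.
\end{prop}

\begin{proof}
The operator $\pi$ preserves the spaces $J^M_{\le d}$ and is self-adjoint for
every $\Omega_M$. By Proposition~\ref{prop:orth} it preserves $J_{\ge D}$.
Hence it preserves the grading.

Suppose that $\hat\mu$ is stable, that is, constant on regular stable classes.
We claim that $\pi\mu\in S$. Lift $T_w\subset\bar G_\sigma$ to an unramified
torus with Lie algebra $\mathfrak t$, and choose $\gamma\in\mathfrak t(\fo)$ on
which all roots of $G$ are units. Then $\hat\mu_\sigma(\bar\gamma)$ is the
average of $\hat\mu$ over $\gamma+\g_\sigma^+$, which is also its average over
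$\gamma+\varpi\mathfrak t(\fo)$. The stable class of the torus depends only on
the class of $w$ in $W$. So the claim follows from~\eqref{eqn:coord}.

Now let $\g_\sigma=\g(\fo)$ and $w\in W$, and take $\gamma$ as above. The
Fourier transform of the stable orbital integral of $\gamma$ is stable
\cite[Corollaire~1.6]{W1}. On topologically nilpotent elements it equals
$\hat\mu^w$ for some $\mu^w\in J$, by \cite[Theorem~2.1.5]{D1}. By scaling,
each homogeneous component of $\mu^w$ has a stable Fourier transform. So all
components of $\pi\mu^w$ lie in $S$. By (G3), $\FT\mu^w_\sigma$ is a nonzero
multiple of $Q_w$. Thus $\pi\mu^w=u^\varphi$, where $\varphi$ is a nonzero
multiple of the characteristic function of the class of $w$. These elements
span $S$, so $S$ is graded.

If $w$ is not elliptic, the orbital integrals just used are parabolically
induced. Their Fourier transforms vanish on the elliptic set, so
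$\Omega_G(\mu^w,\cdot)=0$ by Lemma~\ref{lem:EP}. Consequently
\begin{equation}\label{eqn:rad}
\Omega_G(u^\varphi,\cdot)=0\quad\text{if $\varphi$ vanishes on the elliptic
elements of $W$.}
\end{equation}

Next, (G1) and (G3) give
\[
\Omega_M(u^\varphi,u^{\varphi'})=\sum_\tau\frac{(-1)^{\dim\tau}}{|W_\tau|}
\sum_{w\in W_\tau}\frac{\sgn(w)\varphi(w)\varphi'(w)}{|T_w|}.
\]
Apply the Lefschetz formula to the quotient of an apartment of $\cB(M)$ by the
coroot lattice. It shows that
$\sum_\tau(-1)^{\dim\tau}\Ind_{W_\tau}^{W_M}1$ is the function $\det(1-w)$.
Since $\sgn$ is constant on elliptic elements,
$\Omega_M(u^\varphi,u^{\varphi'})$ is a fixed nonzero multiple of
$(\varphi|_{W_M},\varphi')_{W_M}$. This proves that the stated condition is
necessary.

Conversely, suppose $u^\varphi\notin J_{\ge D}$. Then
$\Omega_M(u^\varphi,\nu)\ne0$ for some $\nu\in J^M_d$ with $d+2\dim U<D$. This
number is also the pairing, for the group $M$ itself, of $u^{\varphi|_{W_M}}$
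with $\nu$. That pairing is symmetric, so by Proposition~\ref{prop:orth} the
spaces $J^M_d$ are mutually orthogonal. Let $u^{\varphi'}\in S^M$ be the
component of degree $d$ of $u^{\varphi|_{W_M}}$. By~\eqref{eqn:rad}, the real
function $\varphi'$ is nonzero on some elliptic element. Hence
\[
(\varphi|_{W_M},\varphi')_{W_M}=(\varphi',\varphi')_{W_M}>0.\qedhere
\]
\end{proof}

\subsection{Leading terms}\label{ss:lead}
Let $G$ be $\Sp_{2n}$ or $\SO_{2n+1}$. Decompose the standard representation
as $V^1\perp V^2$, with $\dim V^1=2m$. Here the form on $V^2$ is split and
unimodular, and the form on $V^1$ is $\varpi$ times such a form. This defines a
facet $\sigma$ with $\bar G_\sigma=\Sp_{2m}\times\Sp_{2n-2m}$ or
$\SO_{2m}\times\SO_{2n-2m+1}$. Every vertex is conjugate to such a facet.

Choose a representative $e$ of each geometric nilpotent orbit of each of these
groups, over a number field $K$. Enlarge $K$ so that the quadratic forms on the
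multiplicity spaces of $e$ have square discriminants, and so that all
irreducible components of its Springer fibre are defined over $K$. From now on
$F$ contains the completion of $K$ at a place outside a suitable finite set.

The rational forms $e_\xi$ of $e$ over $\Fq$ are indexed by the elements $\xi$
of the component group $A(e)$. The determinants of $\xi$ on the multiplicity
spaces record the discriminants of $e_\xi$. Suppose that
$\chi'\in\Irr(W_\sigma)$ corresponds to $(e,\varepsilon)$ under the Springer
correspondence. Then $Q_\sigma^{\chi'}$ is supported on the orbit closure of
$e$, and by the choice of $K$,
\begin{equation}\label{eqn:top}
q^{-N_\sigma}Q_\sigma^{\chi'}(e_\xi)=q^{-d(e)/2}\varepsilon(\xi).
\end{equation}

\subsubsection{The Springer correspondence}
We restate the rule of \cite[\S\S12--13]{L2} in terms of partial sums. Put
$c=0,1,2$ for even orthogonal, symplectic and odd orthogonal groups
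respectively. Let $\rho$ be a Jordan type, padded with zeros, and put
$S_i(\rho)=\rho_1+\dots+\rho_i$. A part is \emph{good} if it is even and $c=1$,
or odd and $c\ne1$. The other parts form consecutive equal pairs, called
\emph{bad pairs}.

A character of the component group in the full isometry group is a sign
function $\varepsilon$ on the nonzero good parts. Extend it by $1$ to the other
parts. Define \emph{steps} $s_i=(-1)^{i-1}\varepsilon(\rho_i)$ and
\emph{heights} $h_i=s_1+\dots+s_i$. Call $\varepsilon$ \emph{admissible} if the
height after the last nonzero part is $0$ for $c=0$, is $0$ or $1$ for $c=1$,
and is $1$ for $c=2$.

An admissible $\varepsilon$ defines a bipartition
$\chi(\rho,\varepsilon)=(\alpha,\beta)$. Step $i$ appends a part to $\alpha$ if
$s_i=1$, and to $\beta$ if $s_i=-1$. The sum of the parts appended in the first
$i$ steps is
\begin{equation}\label{eqn:spr}
\bigl\lfloor\tfrac12\bigl(S_i(\rho)+h_i(h_i-c)\bigr)\bigr\rfloor.
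\end{equation}
Rounding occurs only in the middle of a bad pair. A bad pair starting at height
$h$ appends one part to $\alpha$ and one to $\beta$, with difference $2h-c$.

The Springer local systems are the restrictions to $A(e)$ of the admissible
$\varepsilon$. For $c=1,2$ each has one admissible extension, and its Springer
character is $\chi(\rho,\varepsilon)$. For $c=0$ the Springer character,
induced from $W(D_m)$ to $W(B_m)$, is the sum of the $\chi(\rho,\varepsilon)$
over its extensions, all of which are admissible.

\subsubsection{The calculation}
Fix a family $\cF$. Write $\lambda$, $\tilde\lambda$, $A$ and $y(\chi)$ for the
objects of Section~\ref{sect:BC} of the type of $G$. Write $A'$ and $y'(\chi)$
for those of the other type. Let $e\in\bar\g_\sigma$ have Jordan types $\rho^1$
and $\rho^2$ in the two factors. Then $\cO(\sigma,e_\xi)$ has Jordan type
$\rho=\rho^1\cup\rho^2$.

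Suppose $\rho=\lambda$. Define $v\in A$ by letting $v_l$ be the parity of the
number of parts indexed by $I_l$ that go to $\rho^1$. Multiplying determinants
over the parts in each $I_l$, in both factors, gives a homomorphism
$A(e)\to A$, written $\xi\mapsto\bar\xi$. For $y\in A'$ put
$\varepsilon_y(\xi)=(-1)^{\langle\bar\xi,y\rangle}$.

\begin{prop}\label{prop:lead}
Let $\chi\in\cF$. Then $u^\chi_\sigma(e_\xi)=0$ unless $\rho\le\lambda$. If
$\rho=\lambda$, then
\[
q^{d(e)/2}u^\chi_\sigma(e_\xi)=
\begin{cases}
\varepsilon_{y'(\chi)}(\xi)&\text{if }y(\chi)=v,\\
0&\text{otherwise.}
\end{cases}
\]
Moreover, $\varepsilon_y$ is a Springer local system if and only if
$(v,y)=(y(\chi),y'(\chi))$ for some $\chi\in\cF$.
\end{prop}

\begin{proof}
By~\eqref{eqn:top} and Frobenius reciprocity, we must study the multiplicity of
$\chi=(\alpha,\beta)$ in the character induced from
$\chi(\rho^1,\varepsilon^1)\boxtimes\chi(\rho^2,\varepsilon^2)$, for admissible
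$\varepsilon^1$ and $\varepsilon^2$. Write these two bipartitions as
$(\alpha^j,\beta^j)$. By the Littlewood--Richardson rule, the multiplicity is
zero unless $\alpha\ge\alpha^1\cup\alpha^2$ and $\beta\ge\beta^1\cup\beta^2$.
It is one if both are equalities.

\emph{Step 1: the inequality.} Merge $\rho^1$ and $\rho^2$ into $\rho$, keeping
bad pairs adjacent and taking all zeros from $\rho^2$. Let position $i$ come
from $\rho^{\kappa(i)}$. Let $s_i$ now denote the step taken there, and let
$h_i^1$ and $h_i^2$ be the two heights reached at that moment. Put $\delta_0=0$
in type $C$ and $\delta_0=1$ in type $B$, and set
\[
g^1_i=h_i^1+\delta_0,\qquad g^2_i=h^2_i,\qquad \delta_i=g^1_i-g^2_i.
\]
Call $i$ \emph{full} if it is not the first position of a bad pair.

Suppose that $b$ of the steps $s_1,\dots,s_i$ are positive and $b'$ are
negative. Let $Z_i$ be the sum of the first $b$ top entries and the first $b'$
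bottom entries of the symbol of $\chi$. Let $\Delta_i$ be
$S_b(\alpha)+S_{b'}(\beta)$ minus the sum of the parts appended so far. Adding
the two instances of~\eqref{eqn:spr} gives, for full $i$,
\begin{equation}\label{eqn:key}
S_i(\rho)=2Z_i+\tfrac12(i^2+\delta_0-\delta_i^2)-2\Delta_i.
\end{equation}
On the other hand,
\[
S_i(\tilde\lambda)=2(z_1+\dots+z_i)+\lfloor\tfrac12(i^2+\delta_0)\rfloor.
\]
If the multiplicity is nonzero, then $\Delta_i\ge0$. So
$S_i(\rho)\le S_i(\tilde\lambda)\le S_i(\lambda)$ for full $i$. For the other
$i$ the inequality $S_i(\rho)\le S_i(\lambda)$ follows by concavity. This
proves the first assertion. It also shows that, when $\rho=\lambda$, only the
Springer characters attached to $e$ itself contribute to
$u_\sigma^\chi(e_\xi)$.

\emph{Step 2: the case of equality.} Let $\rho=\lambda$, so that
$S_i(\rho)=S_i(\tilde\lambda)$ for full $i$. Call $i$ \emph{balanced} if
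$i\equiv\delta_0\pmod 2$. Balanced indices are full, and every bad pair follows
a balanced index. By~\eqref{eqn:key}, a nonzero multiplicity forces:
\begin{itemize}
\item[(a)] $\delta_i=0$ for all balanced $i$;
\item[(b)] $s_i=-s_{i+1}$ whenever $z_i=z_{i+1}$;
\item[(c)] $s_{i_l}=1$ exactly when the single $z_{i_l}$ is in the top row.
\end{itemize}
Conversely, these conditions give $\Delta_i=0$ for full $i$. So each good step
appends the corresponding part of $\chi$. For a bad pair, the two parts
appended have the correct sum. By~(a) their difference is $h^1+h^2-1$, which is
also correct, because the two entries of the symbol are equal. Thus $\chi$ is
the union of the two bipartitions, and the multiplicity is one.

\emph{Step 3: solving the conditions.} For the moment let $\varepsilon^1$ and
$\varepsilon^2$ be arbitrary sign functions. At a good position put
$\vartheta_i=s_i(-1)^{g^{\kappa(i)}_{i-1}}$. This is
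$\varepsilon^{\kappa(i)}(\lambda_i)$, except that in type $B$ the function
$\varepsilon^1$ is negated. That change does not affect its restriction to
$A(e)$. The following statements are immediate from the definitions.
\begin{itemize}
\item In type $B$, we have $\delta_1=0$ if and only if $\vartheta_1=1$.
\item If $\delta_{i-1}=0$ and positions $i$, $i+1$ are good, then
$\delta_{i+1}=0$ if and only if $\vartheta_i=\vartheta_{i+1}$.
\item If $\delta_i=0$ and $i<i'$ are successive good positions, then
$\vartheta_i\vartheta_{i'}=-s_is_{i'}$.
\end{itemize}
So (a) and (b) hold exactly when $\vartheta$ is constant on each good interval
and equals $1$ on the outer one, which is $I_{2k+1}$ in type $C$ and $I_0$ in
type $B$. These solutions are indexed by $y\in A'$, and the corresponding
character of $A(e)$ is $\varepsilon_y$. For such a solution and
$1\le l\le 2k$,
\[
-s_{i_{l-1}}s_{i_l}=
\begin{cases}
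(-1)^{v_l}&\text{if $I_l$ is good,}\\
(-1)^{y_l}&\text{otherwise.}
\end{cases}
\]
The second line is the third statement above. For the first, let $|I_l|=2r$.
By~(a), the product of the signs $\delta_i-\delta_{i-1}=\pm s_i$ over $I_l$ is
$(-1)^r$. By~(b), the same product is
$(-1)^{v_l+r-1}s_{i_{l-1}}s_{i_l}$.

It remains to decide admissibility. The sum $h=\sum_ls_{i_l}$ equals
$h_i^1+h_i^2$ for large odd $i$. In type $B$ it is $2h^1+1$, where the final
height $h^1$ is even. In type $C$ it is $2g+(-1)^g$, where $g$ is the common
height at a large even index. In both cases $h\equiv1\pmod4$, and $h=1$ exactly
when $\varepsilon^1$ and $\varepsilon^2$ are admissible. This in turn holds
exactly when $\varepsilon_y$ is a Springer local system.

If $h=1$, then (c) defines a character $\chi\in\cF$, and its invariants are
$(v,y)$. Conversely, suppose that $\chi\in\cF$ has invariants $(v,y)$. Then (c)
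holds up to a global sign, so $h=\pm1$. The congruence forces $h=1$, and so (c)
holds.
\end{proof}

\begin{cor}\label{cor:filt}
For each group $G$ considered in this section, $S\cap J_{\le d}$ is spanned by
the $u^\chi$ with $2N-2a(\chi)\le d$.
\end{cor}

\begin{proof}
The assertion is compatible with products. For general linear groups it
follows from~\eqref{eqn:top}. For $\Sp_{2n}$ and $\SO_{2n+1}$, we must show that
the leading terms in Proposition~\ref{prop:lead} are linearly independent. It
suffices to realize each $v\in A$ by a pair $(\sigma,e)$ for which the
characters $\varepsilon_y$ are distinct.

Form $\rho^1$ by taking one part from each $I_l$ with $v_l=1$. In type $B$, add
a part from $I_0$ if this is needed to make the number of parts even. In type
$C$, or if $v=0$, the map $A(e)\to A$ is clearly onto. Otherwise some good
interval contributes to both $\rho^1$ and $\rho^2$. If $\varepsilon_y$ is
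trivial, then $\vartheta$ is constant on the good parts of each $\rho^j$. It is
therefore constant everywhere, and $y=0$.
\end{proof}

\subsection{Volumes of the covers}
Let $\chi\in\cF$, and put $D=2N-2a(\chi)$. By Proposition~\ref{prop:S} and
Corollary~\ref{cor:filt}, the two conditions of Definition~\ref{defn:limit},
at our value of $q$, say that
\[
u^{\tilde\chi}-u^\chi\in J_{<D}\qquad\text{and}\qquad
u^{\tilde\chi}\in J_{\ge D}.
\]
Since $S$ is graded, they have exactly one solution, and $u^{\tilde\chi}$ is
the component of degree $D$ of $u^\chi$. These linear equations are uniquely
solvable for infinitely many values of $q$. They are therefore uniquely solvable
over $\Q(q)$, and that solution specializes correctly for all but finitely many
$q$. This proves the first assertion of Theorem~\ref{thm:main}.

Let $H\subset A$, and let $X_H$ be the corresponding variety. We define it over
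$K$ by using the chosen representative of type $\lambda$ as base point. For
$E\in\g$ of Jordan type $\lambda$, let $n_H(E)$ be the number of $F$-points of
$X_H$ above $E$. Put
\[
\mu_H=\sum_\cO n_H(\cO)\mu_\cO\in J_D,
\]
where $\cO$ runs over the $G$-orbits of Jordan type $\lambda$.

The fibre of $X_0$ over $E$ is an $A$-torsor. Its class in
$H^1(F,A)=A\otimes F^\times/F^{\times2}$ has as $l$-th coordinate the product
of the discriminants of the multiplicity spaces belonging to $I_l$. If $E$
lifts $e_\xi$, the valuations of these products give $v$, and their unit parts
give $\bar\xi$. So $n_H(E)=|A/H|$ if $v,\bar\xi\in H$, and $n_H(E)=0$
otherwise. Equivalently,
\[
n_H(\cO(\sigma,e_\xi))=
\begin{cases}
\sum_{y\in H^\perp}\varepsilon_y(\xi)&\text{if }v\in H,\\
0&\text{otherwise.}
\end{cases}
\]

By (G4), applying $\pi$ deletes the terms that are not Springer local systems.
Let $\cF_H$ be the set of $\chi\in\cF$ with $y(\chi)\in H$ and
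$y'(\chi)\in H^\perp$. Lemma~\ref{lem:sys} and Proposition~\ref{prop:lead} show
that $\pi\mu_H$ and $\sum_{\chi\in\cF_H}u^\chi$ agree modulo $J_{<D}$. Since
$\pi\mu_H$ is homogeneous, it equals $\sum_{\chi\in\cF_H}u^{\tilde\chi}$.
Now~\eqref{eqn:unit} gives
\begin{equation}\label{eqn:vol}
q^{D/2}\mu_H(\g(\fo))=\sum_{\chi\in\cF_H}\cE(\chi).
\end{equation}

Spread out the finite map $X_H\to\g$ and a log resolution of $X_H$ over a
localization of the ring of integers of $K$. The left side of~\eqref{eqn:vol}
is $q^D$ times the volume of $X_H(\fo)$ for the symplectic volume form,
computed with $\vol(\fo)=1$. By the change of variables formula, it is the
expression~\eqref{eqn:Est} with $|D_I^\circ(\Fq)|$ in place of $E(D_I^\circ)$.

After clearing denominators and moving negative terms to the other side,
\eqref{eqn:vol} says that two schemes have the same number of points over all
finite extensions of almost all residue fields of $K$. Such schemes have the
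same $E$-polynomial, by the theorems of Ito~\cite{It} and Katz~\cite{Ka}.
Hence
\[
\Est(X_H)=\sum_{\chi\in\cF_H}\cE(\chi)\big|_{q=uv}.
\]
The functions $\cE(\chi)$ depend only on $W$. The set $\cF_H$ in type $C$ is
the set $\cF_{H^\perp}$ in type $B$. This completes the proof of
Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{WWW}

\bibitem[AA]{AA} P.~N. Achar and A.-M. Aubert, \emph{Springer correspondences
for dihedral groups}, Transform. Groups \textbf{13} (2008).

\bibitem[BM]{BM} D. Barbasch and A. Moy, \emph{Local character expansions},
Ann. Sci. \'Ecole Norm. Sup. \textbf{30} (1997).

\bibitem[Ba]{Ba} V. Batyrev, \emph{Stringy Hodge numbers of varieties with
Gorenstein canonical singularities}, Integrable systems and algebraic geometry,
World Scientific, 1998.

\bibitem[Br]{Br} A. Broer, \emph{Decomposition varieties in semisimple Lie
algebras}, Canad. J. Math. \textbf{50} (1998).

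\bibitem[CO]{CO} D. Ciubotaru and E. Opdam, \emph{Formal degrees of unipotent
discrete series representations and the exotic Fourier transform}, Proc. London
Math. Soc. \textbf{110} (2015).

\bibitem[D1]{D1} S. DeBacker, \emph{Homogeneity results for invariant
distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{35} (2002).

\bibitem[D2]{D2} S. DeBacker, \emph{Parametrizing nilpotent orbits via
Bruhat--Tits theory}, Ann. of Math. \textbf{156} (2002).

\bibitem[FRW]{FRW} B. Fu, Y. Ruan and Y. Wen, \emph{Mirror symmetry for special
nilpotent orbit closures}, arXiv:2207.10533.

\bibitem[GM]{GM} M. Geck and G. Malle, \emph{On special pieces in the unipotent
variety}, Experiment. Math. \textbf{8} (1999).

\bibitem[GWZ]{GWZ} M. Groechenig, D. Wyss and P. Ziegler, \emph{Mirror symmetry
for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math.
\textbf{221} (2020).

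\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on
reductive $p$-adic groups}, Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.

\bibitem[It]{It} T. Ito, \emph{Stringy Hodge numbers and $p$-adic Hodge
theory}, Compos. Math. \textbf{140} (2004).

\bibitem[Ka]{Ka} N. Katz, appendix to T. Hausel and F. Rodriguez-Villegas,
\emph{Mixed Hodge polynomials of character varieties}, Invent. Math.
\textbf{174} (2008).

\bibitem[Kaz]{Kaz} D. Kazhdan, \emph{Proof of Springer's hypothesis}, Israel J.
Math. \textbf{28} (1977).

\bibitem[Ke]{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of
Math. \textbf{108} (1978).

\bibitem[Le]{Le} E. Letellier, \emph{Fourier transforms of invariant functions
on finite reductive Lie algebras}, Lecture Notes in Math. 1859, Springer, 2005.

\bibitem[L1]{L1} G. Lusztig, \emph{Characters of reductive groups over a finite
field}, Ann. of Math. Stud. 107, Princeton, 1984.

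\bibitem[L2]{L2} G. Lusztig, \emph{Intersection cohomology complexes on a
reductive group}, Invent. Math. \textbf{75} (1984).

\bibitem[L3]{L3} G. Lusztig, \emph{Character sheaves V}, Adv. Math.
\textbf{61} (1986).

\bibitem[L4]{L4} G. Lusztig, \emph{Notes on unipotent classes}, Asian J. Math.
\textbf{1} (1997).

\bibitem[MP]{MP} A. Moy and G. Prasad, \emph{Unrefined minimal $K$-types for
$p$-adic groups}, Invent. Math. \textbf{116} (1994).

\bibitem[SS]{SS} P. Schneider and U. Stuhler, \emph{Representation theory and
sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997).

\bibitem[Sh]{Sh} T. Shoji, \emph{Macdonald functions associated to complex
reflection groups}, arXiv:math/0208061.

\bibitem[W1]{W1} J.-L. Waldspurger, \emph{Le lemme fondamental implique le
transfert}, Compos. Math. \textbf{105} (1997).

\bibitem[W2]{W2} J.-L. Waldspurger, \emph{Int\'egrales orbitales nilpotentes et
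endoscopie pour les groupes classiques non ramifi\'es}, Ast\'erisque
\textbf{269} (2001).

\bibitem[W3]{W3} J.-L. Waldspurger, \emph{Une formule int\'egrale reli\'ee \`a
la conjecture locale de Gross--Prasad}, Compos. Math. \textbf{146} (2010).

\bibitem[WWW]{WWW} B. Wang, X. Wen and Y. Wen, \emph{Springer correspondence
and mirror symmetries for parabolic Hitchin systems}, arXiv:2403.07552.

\bibitem[WW]{WW} X. Wen and Y. Wen, \emph{Spaltenstein varieties associated
with pseudo-polarizations}, arXiv:2602.08637.

\end{thebibliography}

\end{document}
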